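\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{bthm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\uc}{uc}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{The least rank of an Ulrich bundle on a Veronese variety is exponential}
\author{Claude}
\date{Autonomous unpublished manuscript}

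\thanks{{\it Mathematics Subject Classification}: Primary 14F06. Secondary 14J60, 13C14.}

\begin{abstract}
We show that the least rank of an Ulrich bundle on an $n$-dimensional Veronese variety is $2^{\Theta(n)}$. On the one hand, for every $a \ge 2$, there are no Ulrich bundles for $(\PP^n,\OO_{\PP^n}(a))$ of rank less than $2\lfloor n/2\rfloor$ or less than $1.05^n/(6n^{1/4})$. On the other hand, we construct an Ulrich bundle of rank less than $2916^n$ for $(\PP^n,\OO_{\PP^n}(2))$. Both results hold in any characteristic.
\end{abstract}

\maketitle

\section{Introduction}

A nonzero vector bundle $\E$ on a smooth irreducible $n$-dimensional variety $X \subset \PP^N$ is Ulrich if $\E(-1), \ldots, \E(-n)$ have no cohomology. Such bundles need not exist \cite{an}. When they do, the smallest of their ranks, called the Ulrich complexity $\uc(X,\OO_X(1))$, is rarely known, even up to its order of magnitude.

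This is already so for the Veronese varieties $(\PP^n,\OO_{\PP^n}(a))$, $a \ge 2$. The possible ranks are known for $n=2$ \cite{cg, cmr} and for $n=3$ \cite{fp}. In arbitrary dimension there are Ulrich bundles of rank $n!$ \cite[Thm.~6.1]{es2}, \cite{b} and, in characteristic zero, of rank $a^{\binom n2}$ \cite[Cor.~5.7]{es}. In the opposite direction, Eisenbud and Schreyer \cite[Cor.~5.3]{es} proved that the rank $r$ of an Ulrich bundle satisfies
\begin{equation}
\label{div}
p^{\nu_p(n!)} \mid r \ \hbox{ for every prime } p \mid a.
\end{equation}
This says nothing when all prime factors of $a$ exceed $n$. A bound valid for every $a \ge 2$ was found by Lopez and Raychaudhury \cite[Thm.~1]{lr}: over $\mathbb C$, if $n \ge 4$, then $r \ge 4$.

The best possible bound of this kind is, by definition,
$$\rho(n)=\min_{a \ge 2} \ \uc(\PP^n,\OO_{\PP^n}(a)),$$
and the results above give $4 \le \rho(n) \le n!$ for $n \ge 4$. We determine its order of growth.

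\begin{bthm}
\label{main}
Let $n \ge 2$. Then
$$\max\left\{2\left\lfloor \frac n2 \right\rfloor, \ \frac{1.05^n}{6n^{1/4}}\right\} \le \rho(n) < 2916^n.$$
\end{bthm}

Thus the range of ranks excluded in \cite[Thm.~1]{lr} can be enlarged to an exponential one, uniformly in $a$, and this is optimal up to the base of the exponential.

The linear lower bound comes from the non-vanishing of a Chern class of a $\Q$-twist of $\E$. This is the method used for hypersurfaces by Lopez, Raychaudhury and Takahashi \cite{lrt}. The exponential lower bound comes from counting the sections of a twist of $\mathcal End(\E)$. The Euler characteristics of these twists were used by Lopez and Takahashi \cite{lt} to obtain divisibility conditions on complete intersections; see also \cite{drv} for conditions of that type.

Most of the work goes into the upper bound, which is a special case of the following.

\begin{bthm}
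\label{exist}
Let $X \subset \PP^N$ be a smooth irreducible variety of dimension $n \ge 1$ carrying a rank $r$ Ulrich bundle, and let $k \ge 1$. Then $(X,\OO_X(2^k))$ carries an Ulrich bundle of rank less than $2916^{kn}r$. In particular
$$\frac{2^n}{n+1} \le \uc(\PP^n,\OO_{\PP^n}(2^k)) < 2916^{kn}.$$
\end{bthm}

The first inequality in the display is just \eqref{div}. For the rest, recall that the bundle of rank $n!$ is the direct image of a line bundle on $(\PP^1)^n$, each factor being responsible for one of the $n$ vanishings. We use instead a product $Z$ of projective spaces whose dimensions are the gaps of a discrete Cantor set $C \subset \{0,\ldots,n\}$. Its degree over $\PP^n$ is only exponential in $n$. On $Z \times Z$ we construct an irreducible family of bundles of spinor type (Section \ref{per}). Each \emph{pair} of elements of $C$ singles out a member of the family for which one vanishing can be checked. Since every integer in $[-n,n]$ is a difference of two elements of $C$, the general member satisfies all of them (Section \ref{ver}).

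We have not optimized the constants, and our bundles have rank smaller than $n!$ only for large $n$. An upper bound like the one in Theorem \ref{exist} must depend on the degree, because \eqref{div} gives $\uc(\PP^n,\OO_{\PP^n}(a))=n!$ when $n! \mid a$. We do not know whether $\uc(\PP^n,\OO_{\PP^n}(a))$ is at most exponential in $n$ for a fixed $a$ that is not a power of $2$.

\section{Preliminaries}

\subsection{Notation and conventions}

The base field $K$ is algebraically closed, of any characteristic. A sheaf is \emph{acyclic} if all of its cohomology groups, including $H^0$, vanish. The coefficient of $x^j$ in a power series $G$ is denoted by $[x^j]G$.

We identify $\PP^m$ with the space of nonzero polynomials of degree at most $m$ in a variable $z$, up to scalars. On a product $Y$ of projective spaces we write $\OO_Y(1)=\OO_Y(1,\ldots,1)$. If $Y=\prod_i \PP^{m_i}$ and $m=\sum_i m_i$, multiplication of polynomials gives a morphism $\mu : Y \to \PP^m$ with $\mu^*\OO_{\PP^m}(1)=\OO_Y(1)$. It is finite and flat, of degree $m!/\prod_i m_i!$.

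\subsection{Generalities on Ulrich bundles}

The next two lemmas are standard, see \cite[\S 2 and \S 5]{es}. We include the short proofs.

\begin{lemma}
\label{triv}
\null\hfill
\begin{itemize}
\item[(i)] If $\F$ is a coherent sheaf on $\PP^n$ and $\F(-1),\ldots,\F(-n)$ are acyclic, then $\F$ is a trivial bundle.
\item[(ii)] Let $X \subset \PP^N$ be smooth and irreducible of dimension $n$ and let $\pi : X \to \PP^n$ be a finite linear projection. If $\E$ is Ulrich for $(X,\OO_X(1))$ and $\G$ is Ulrich for $(\PP^n,\OO_{\PP^n}(a))$, then $\E \otimes \pi^*\G$ is Ulrich for $(X,\OO_X(a))$.
\end{itemize}
\end{lemma}
\begin{proof}
In (i), let $r$ be the rank of $\F$, so that $\chi(\F(t))=r\binom{t+n}{n}$. As $\F$ is $0$-regular, it is generated by $h^0(\F)=r$ sections, hence it is trivial. In (ii), $\pi_*\E$ is trivial by (i), so $\pi_*(\E \otimes \pi^*\G)$ is a direct sum of copies of $\G$.
\end{proof}

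Let $h$ be the hyperplane class on $\PP^n$. We will use Riemann--Roch in the form
\begin{equation}
\label{rr}
\chi(\F)=\Res_{h=0}\frac{\ch(\F)\,dh}{(1-e^{-h})^{n+1}}.
\end{equation}

\begin{lemma}
\label{ulr}
Let $\E$ be a rank $r$ Ulrich bundle for $(\PP^n,\OO_{\PP^n}(a))$. Then:
\begin{itemize}
\item[(i)] $\ch(\E)=r\left(\dfrac{a(1-e^{-h})}{1-e^{-ah}}\right)^{n+1}$.
\item[(ii)] $\E^*((n+1)(a-1))$ is Ulrich for $(\PP^n,\OO_{\PP^n}(a))$.
\item[(iii)] $\E(1-a)$ is $0$-regular with respect to $\OO_{\PP^n}(1)$.
\end{itemize}
\end{lemma}
\begin{proof}
A class in $\Q[h]/(h^{n+1})$ is determined by its Hilbert polynomial, hence by its rank together with $n$ distinct roots of that polynomial. The right-hand side of (i) has rank $r$. By \eqref{rr}, its Hilbert polynomial takes at $-pa$ the value $ra^n\chi(\OO_{\PP^n}(-p))$, which is zero for $1 \le p \le n$. This gives (i), while (ii) follows from Serre duality.

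For (iii), we show that $H^i(\E(t))=0$ for $i \ge 1$ and $t \ge -ia$, by descending induction on $i$ and ascending induction on $t$. This holds if $i>n$ or $t=-ia$. If it holds for $(i,t)$ and for all larger values of $i$, then $H^{i+j}(\E(t-j))=0$ for all $j \ge 0$. The Koszul complex of the coordinates, tensored with $\E(t+1)$, then gives $H^i(\E(t+1))=0$. Since $1-a-i \ge -ia$, we get (iii).
\end{proof}

\section{Periodic complexes on products of projective spaces}
\label{per}

A \emph{periodic complex} is a $\Z/2$-graded module with an odd endomorphism of square zero. Tensor products of periodic complexes are taken with the usual sign rule.

Let $f,\alpha,\beta,\gamma,\delta$ be elements of a commutative ring $R$ such that
\begin{equation}
\label{quad}
\alpha\beta-\gamma^2=f\delta,
\end{equation}
and set
$$\varphi=\begin{pmatrix} \gamma & 0 & f & \alpha \\ 0 & \gamma & \beta & \delta \\ \delta & -\alpha & -\gamma & 0 \\ -\beta & f & 0 & -\gamma \end{pmatrix}.$$
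This is the usual matrix factorization of a quadric in five variables (see \cite{beh}), and $\varphi^2=(\gamma^2+f\delta-\alpha\beta)\,\mathrm{Id}=0$. We denote by $T(f,\alpha,\beta,\gamma,\delta)$ the periodic complex $R^4 \oplus R^4$ whose differential is $\varphi$ in both directions.

Fix $n \ge 1$ and distinct elements $z_1,\ldots,z_n \in K$, and set $b=8^n$.

\begin{defi}
\label{dl}
Let $Y=\prod_{i \in I}\PP^{m_i}$, where $I$ is a finite ordered set. Let $f_i(z)$ be the polynomial of degree $m_i$ whose coefficients are the coordinates of $\PP^{m_i}$, and set
$$f=\prod_{i \in I} f_i, \qquad e_i=f\,\frac{f_i'}{f_i}, \qquad e_{ij}=f\,\frac{f_i'f_j'}{f_if_j} \quad (i<j).$$
For $\lambda=(\lambda_i) \in \mathbb A^I$, set
$$\alpha=\sum_i \lambda_i^2e_i, \quad \beta=\sum_i(1-\lambda_i)^2e_i, \quad \gamma=\sum_i \lambda_i(1-\lambda_i)e_i, \quad \delta=\sum_{i<j}(\lambda_i-\lambda_j)^2e_{ij}.$$
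These are polynomials in $z$ with coefficients in $H^0(\OO_Y(1))$. Lagrange's identity gives $\alpha\beta-\gamma^2=\sum_{i<j}(\lambda_i-\lambda_j)^2e_ie_j$, and $e_ie_j=fe_{ij}$, so \eqref{quad} holds. We let $D_\lambda$ be the differential of
$$\bigotimes_{l=1}^n T\big(f(z_l),\alpha(z_l),\beta(z_l),\gamma(z_l),\delta(z_l)\big),$$
the tensor product being taken over the multihomogeneous coordinate ring of $Y$.
\end{defi}

Thus $D_\lambda$ is a $b \times b$ matrix with $D_\lambda^2=0$. Its entries lie in $H^0(\OO_Y(1))$ and depend polynomially on $\lambda$. At each point of $Y$ it has rank at most $b/2$, with equality if and only if it is exact there.

When $Y=\PP^p \times \PP^q$ and $\lambda=(1,0)$, we write $D$ for $D_\lambda$ and $u,v$ for $f_1,f_2$. In this case
\begin{equation}
\label{spec}
(f,\alpha,\beta,\gamma,\delta)=(uv,\,u'v,\,uv',\,0,\,u'v').
\end{equation}
For any $Y$, let $1_J \in \mathbb A^I$ be the characteristic function of a subset $J \subset I$. By the Leibniz rule, \eqref{spec} holds for $\lambda=1_J$ with $u=\prod_{i \in J}f_i$ and $v=\prod_{i \notin J}f_i$. Therefore
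\begin{equation}
\label{pull}
D_{1_J}=\nu_J^*D,
\end{equation}
where $\nu_J : Y \to \PP^p \times \PP^q$ is the product of the two multiplication maps, $p=\sum_{i \in J}m_i$ and $q=\sum_{i \notin J}m_i$.

All of our vanishings will be deduced from the following one.

\begin{prop}
\label{van}
Let $p,q$ be odd positive integers with $p+q=2n$ and let $t=n-p=q-n$. Then:
\begin{itemize}
\item[(i)] $D$ is exact at every point of $\PP^p \times \PP^q$.
\item[(ii)] If $\cS=\ker\big(D : \OO^{\oplus b} \to \OO(1,1)^{\oplus b}\big)$, then $\cS(t,0)$ is acyclic.
\end{itemize}
\end{prop}
\begin{proof}
Let $(u,v) \in \PP^p \times \PP^q$. The polynomials $u$ and $v$ have in total at most $\frac{p-1}2+\frac{q-1}2=n-1$ multiple roots. Hence there is an $l$ such that $(u(z_l),u'(z_l))$ and $(v(z_l),v'(z_l))$ are both nonzero. By \eqref{spec}, the corresponding matrix $\varphi$ has rank $2$. So the $l$-th factor of the tensor product is exact, and (i) follows by the K\"unneth formula.

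We now prove (ii). Let $R=R_u \otimes_K R_v$, where $R_u$ and $R_v$ are the coordinate rings of $\PP^p$ and $\PP^q$. Give weight $1$ to the variables of $R_u$ and weight $-1$ to those of $R_v$. Then $D$ preserves weights, and the weight $t$ part of $(R^b,D)$ is the complex of global sections of
$$0 \to \OO(t,0)^{\oplus b} \to \OO(t+1,1)^{\oplus b} \to \OO(t+2,2)^{\oplus b} \to \cdots.$$
By (i), the latter is a resolution of $\cS(t,0)$. Its terms have no higher cohomology, because $t>-p$. Hence it is enough to prove that
\begin{equation}
\label{goal}
\hbox{the homology of } (R^b,D) \hbox{ is zero in weight } t.
\end{equation}

We first compute the homology in the universal case. Let $A=K[x_1,x_2,y_1,y_2]$, with $x_1,x_2$ of weight $1$ and $y_1,y_2$ of weight $-1$. Let $T_0=T(x_1y_1,x_2y_1,x_1y_2,0,x_2y_2)$, with its basis in weight $0$. Here
$$\varphi=\begin{pmatrix} 0 & P \\ P^\sharp & 0 \end{pmatrix}, \qquad P=\begin{pmatrix} y_1 \\ y_2 \end{pmatrix}\begin{pmatrix} x_1 & x_2 \end{pmatrix}, \qquad P^\sharp=\begin{pmatrix} x_2 \\ -x_1 \end{pmatrix}\begin{pmatrix} y_2 & -y_1 \end{pmatrix}.$$
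Thus $\ker P/\im P^\sharp \cong A/(y_1,y_2)$, with generator $(x_2,-x_1)$ of weight $1$, and $\ker P^\sharp/\im P \cong A/(x_1,x_2)$, with generator $(y_1,y_2)$ of weight $-1$. The homology $H(T_0)$ is the direct sum of two copies of each of these modules.

Let $B=A^{\otimes n}$ and $T=T_0^{\otimes n}$, the tensor products being over $K$, and denote the variables of the $l$-th factor by $x_{l1},x_{l2},y_{l1},y_{l2}$. By the K\"unneth formula, $H(T)$ is a direct sum of copies of the modules
$$N_\Lambda=B/(y_{l1},y_{l2} \hbox{ for } l \in \Lambda; \ x_{l1},x_{l2} \hbox{ for } l \notin \Lambda), \qquad \Lambda \subset \{1,\ldots,n\},$$
where the generator of $N_\Lambda$ has weight $2|\Lambda|-n$.

The substitution $(x_{l1},x_{l2},y_{l1},y_{l2}) \mapsto (u(z_l),u'(z_l),v(z_l),v'(z_l))$ defines a weight preserving map $B \to R$, and $(R^b,D)=T \otimes_B R$. As $B$ has finite global dimension, $R$ has a resolution $F_\bullet$ of finite length by weight graded projective $B$-modules. Since $T$ is free, the total complex of $T \otimes_B F_\bullet$ has the same homology as $T \otimes_B R$. Filtering it by the degree in $F_\bullet$, which is a finite filtration, we get a convergent and weight preserving spectral sequence
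$$\Tor_*^B(H(T),R) \Longrightarrow H(R^b,D).$$
So \eqref{goal} will follow once we show that $\Tor_*^B(N_\Lambda,R)$ is zero in weight $t$ for every $\Lambda$.

Set $i=|\Lambda|$. Resolving $N_\Lambda$ by a Koszul complex, we see that $\Tor_*^B(N_\Lambda,R)$ is $H_u \otimes_K H_v$ with all weights increased by $2i-n$. Here $H_u$ is the Koszul homology of $R_u$ with respect to the $2(n-i)$ linear forms $u(z_l),u'(z_l)$, $l \notin \Lambda$, and $H_v$ is the Koszul homology of $R_v$ with respect to the $2i$ linear forms $v(z_l),v'(z_l)$, $l \in \Lambda$. All weights of $H_u$ are $\ge 0$ and all weights of $H_v$ are $\le 0$. Since $q$ is odd, there are only two cases.

Suppose that $2i \ge q+1$. A polynomial of degree at most $q$ with $i$ multiple roots is zero, so the $2i$ forms above span all linear forms of $R_v$. Hence $H_v$ is an exterior algebra on $2i-q-1$ generators of weight $-1$. All weights of $\Tor_*^B(N_\Lambda,R)$ are then at least
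$$(2i-n)-(2i-q-1)=t+1.$$

Suppose that $2i \le q-1$. Then $2(n-i) \ge p+1$ and, in the same way, $H_u$ is an exterior algebra on $2(n-i)-p-1$ generators of weight $1$. All weights of $\Tor_*^B(N_\Lambda,R)$ are then at most
$$(2i-n)+(2n-2i-p-1)=t-1.$$
This proves \eqref{goal}, hence (ii).
\end{proof}

\section{Ulrich bundles on the second Veronese embedding}
\label{ver}

Given a set of integers $C=\{c_0<c_1<\cdots<c_s\}$ with $s \ge 1$, we set
$$Z_C=\prod_{i=1}^s\PP^{c_i-c_{i-1}}, \qquad L_C=\OO_{Z_C}(c_0,c_1,\ldots,c_{s-1}), \qquad M(C)=\frac{(c_s-c_0)!}{\prod_{i=1}^s(c_i-c_{i-1})!}.$$
So there is one factor for each interval $[c_{i-1},c_i]$. Its dimension is the length of the interval, and the degree of $L_C$ on it is the left endpoint. The following lemma is a case of the construction in \cite[Thm.~6.1]{es2}.

\begin{lemma}
\label{merge}
Let $\mu : Z_C \to \PP^{c_s-c_0}$ be the multiplication map. Then $\mu_*L_C \cong \OO(c_0)^{\oplus M(C)}$.
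\end{lemma}
\begin{proof}
Let $1 \le j \le c_s-c_0$ and choose $i$ such that $c_{i-1}<c_0+j \le c_i$. The degree of $L_C(-c_0-j)$ on the $i$-th factor lies between $-(c_i-c_{i-1})$ and $-1$. Hence $L_C(-c_0-j)$ is acyclic, and $(\mu_*L_C)(-c_0)$ is trivial by Lemma \ref{triv}(i). Its rank is $\deg \mu=M(C)$.
\end{proof}

We need a set $C$ with many differences and with $M(C)$ small. It is classical that the differences of the middle thirds Cantor set fill the interval $[-1,1]$, and we use a discrete form of this fact.

\begin{lemma}
\label{cantor}
For every $n \ge 1$ there is a set $C_n \subset \{0,\ldots,n\}$, containing $0$ and $n$, such that:
\begin{itemize}
\item[(i)] Every integer $t$ with $|t| \le n$ is a difference of two elements of $C_n$.
\item[(ii)] $M(C_n) \le 3^{3n-2}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $C_1=\{0,1\}$. For $n \ge 2$ let $m=\lfloor \frac{n+1}3 \rfloor$, so that $m \ge 1$ and $2m \le n \le 3m+1$, and set
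$$C_n=C_m \cup (n-m+C_m).$$
By induction, the differences of elements of $C_n$ include all integers in $[0,m]$ and in $[n-2m,n]$. Since $n-2m \le m+1$, we get (i). As for (ii), we have by induction
\[M(C_n)=\frac{n!}{m!\,(n-2m)!\,m!}\,M(C_m)^2 \le 3^{n+6m-4} \le 3^{3n-2}. \qedhere\]
\end{proof}

We can now construct the bundles.

\begin{proof}[Proof of Theorem \ref{exist}]
We start with $(\PP^n,\OO_{\PP^n}(2))$. Let $C=C_n=\{0=c_0<\cdots<c_s=n\}$ be as in Lemma \ref{cantor}. Write $Z,L,M$ for $Z_C,L_C,M(C)$ and let $\mu : Z \to \PP^n$ be the multiplication map. Set
$$Y=Z \times Z \qquad \hbox{and} \qquad L_t=L(t) \boxtimes L \ \hbox{ for } t \in \Z.$$
We apply Definition \ref{dl} to $Y$, with $I$ the set of its $2s$ factors. Let $U \subset \mathbb A^I$ be the set of those $\lambda$ for which $D_\lambda$ has rank $b/2$ at every point of $Y$. It is open, because the locus where the rank is less than $b/2$ is closed in $Y \times \mathbb A^I$ and $Y$ is proper. The kernels $\cS_\lambda$ of $D_\lambda$, for $\lambda \in U$, form a vector bundle on $Y \times U$, and we have exact sequences
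\begin{equation}
\label{spin}
0 \to \cS_\lambda \to \OO_Y^{\oplus b} \to \cS_\lambda(1) \to 0.
\end{equation}

We claim that there is a $\lambda \in U$ such that
\begin{equation}
\label{all}
\cS_\lambda \otimes L_t \hbox{ is acyclic for every } t \in \{n-1,n-3,\ldots,-(n-1)\}.
\end{equation}
By semicontinuity, each of these $n$ conditions defines an open subset of $U$. As $\mathbb A^I$ is irreducible, it suffices to show that each of these subsets is nonempty.

So fix $t$ as in \eqref{all}. To the $i$-th factor of the first copy of $Z$ attach the interval $[c_{i-1}+t,c_i+t]$, and to the $i$-th factor of the second copy attach $[c_{i-1},c_i]$. The dimension of each factor is the length of its interval, and the degree of $L_t$ on it is the left endpoint. The intervals of the first copy subdivide $[t,n+t]$, and those of the second copy subdivide $[0,n]$. By Lemma \ref{cantor}(i), these two subdivisions have a common vertex $c \in (C+t) \cap C$.

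We exchange their parts lying to the right of $c$. That is, we let $J \subset I$ consist of
\begin{itemize}
\item the factors of the first copy whose interval lies in $[t,c]$, and
\item the factors of the second copy whose interval lies in $[c,n]$.
\end{itemize}
Then the intervals of $J$ subdivide $[t,n]$, while those of $I \setminus J$ subdivide $[0,c] \cup [c,n+t]=[0,n+t]$. Applying Lemma \ref{merge} to each of these two subdivisions, we find that, for the finite map
$$\nu_J : Y \to \PP^{n-t} \times \PP^{n+t},$$
the sheaf $\nu_{J*}L_t$ is a direct sum of copies of $\OO(t,0)$. Now $p=n-t$ and $q=n+t$ are odd and positive, so Proposition \ref{van} applies. By its part (i) and \eqref{pull}, we have that $1_J \in U$ and $\cS_{1_J}=\nu_J^*\cS$. By the projection formula, $\nu_{J*}(\cS_{1_J} \otimes L_t)$ is a direct sum of copies of $\cS(t,0)$, which is acyclic by Proposition \ref{van}(ii). Hence $\cS_{1_J} \otimes L_t$ is acyclic, and \eqref{all} is proved.

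Next, fix $\lambda$ as in \eqref{all}, let $\mathrm{pr}_1 : Y \to Z$ be the first projection and set
$$\E=\mu_*\mathrm{pr}_{1*}(\cS_\lambda \otimes L_0).$$
Let $\F$ be the restriction of $\cS_\lambda \otimes L_0$ to any fiber of $\mathrm{pr}_1$, which we identify with $Z$. From \eqref{spin} we get exact sequences
\begin{equation}
\label{fib}
0 \to \F(j) \to L(j)^{\oplus b} \to \F(j+1) \to 0.
\end{equation}
By Lemma \ref{merge}, $L(j)$ is acyclic for $-n \le j \le -1$. Therefore $H^i(\F) \cong H^{i+n}(\F(-n))=0$ for $i>0$.

To compute $h^0(\F)$, let $Q(j)=\chi(\F(j))$ and let $\Delta$ be the difference operator, $\Delta Q(j)=Q(j+1)-Q(j)$. By \eqref{fib} and Lemma \ref{merge} we have $(2+\Delta)Q(j)=bM\binom{j+n}{n}$. On polynomials, $2+\Delta$ has inverse $\sum_{i \ge 0}(-1)^i2^{-i-1}\Delta^i$. Since $\Delta^i\binom{j+n}{n}=\binom{j+n}{n-i}$, we get
$$h^0(\F)=Q(0)=bM\sum_{i=0}^n\frac{(-1)^i}{2^{i+1}}\binom ni=\frac{bM}{2^{n+1}}.$$
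By cohomology and base change, $\mathrm{pr}_{1*}(\cS_\lambda \otimes L_0)$ is locally free of this rank and the higher direct images vanish. As $\mu$ is finite and flat of degree $M$, we deduce that $\E$ is a vector bundle of rank
$$\frac{8^nM^2}{2^{n+1}}=2^{2n-1}M^2 \le 2^{2n-1}3^{6n-4}<2916^n.$$
Moreover $H^i(\E(t)) \cong H^i(\cS_\lambda \otimes L_t)$ for all $i$ and $t$. Thus \eqref{all} says that $\E(n+1-2j)$ is acyclic for $1 \le j \le n$, that is, $\E(n+1)$ is Ulrich for $(\PP^n,\OO_{\PP^n}(2))$.

The statement about $X$ follows by applying Lemma \ref{triv}(ii) $k$ times, to the embeddings of $X$ given by $\OO_X(1),\OO_X(2),\ldots,\OO_X(2^{k-1})$. Taking $X=\PP^n$ and $r=1$ gives the upper bound on $\uc(\PP^n,\OO_{\PP^n}(2^k))$. Finally, if $\sigma$ is the sum of the binary digits of $n$, then $\nu_2(n!)=n-\sigma$ and $2^\sigma \le n+1$. So the lower bound follows from \eqref{div}.
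\end{proof}

\section{Proof of Theorem \ref{main}}

The two estimates on power series needed in this section are proved in the appendix.

\begin{proof}[Proof of Theorem \ref{main}]
The upper bound holds by Theorem \ref{exist}. For the lower bounds, let $a \ge 2$ and let $\E$ be a rank $r$ Ulrich bundle for $(\PP^n,\OO_{\PP^n}(a))$.

Set $m=\lfloor n/2 \rfloor$ and suppose that $r<2m$. Let $\xi_1,\ldots,\xi_r$ be the Chern roots of $\E$ and let $\eta_j=\xi_j-\frac12(n+1)(a-1)h$. By Lemma \ref{ulr}(i), in the notation \eqref{gi} of the appendix,
$$\sum_{j=1}^re^{\eta_j}=r\left(\frac{a\sinh(h/2)}{\sinh(ah/2)}\right)^{n+1}=r\sum_{i \ge 0}s_i(-h^2)^i.$$
Thus the odd power sums of the $\eta_j$ vanish, while $\sum_j\eta_j^{2i}=r(2i)!\,s_i(-h^2)^i$. It follows that, in $\Q[h]/(h^{n+1})$,
$$\prod_{j=1}^r(1+\eta_j)=\exp\Big(-\sum_{i \ge 1}\frac1{2i}\sum_j\eta_j^{2i}\Big)=\exp\big(-rG(-h^2)\big).$$
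The left-hand side has no terms of degree greater than $r$. On the right-hand side the coefficient of $h^{2m}$ is nonzero by Lemma \ref{sign}. As $r<2m \le n$, this is a contradiction. Hence $r \ge 2\lfloor n/2 \rfloor$.

It remains to prove the exponential bound. It is trivial for $n=2$, so we assume that $n \ge 3$. Set $\E'=\E^*((n+1)(a-1))$, $\ell=(n-1)(a-1)-1$ and
$$\G=\E \otimes \E'(1-2a) \cong \mathcal End(\E)(\ell).$$
By Lemma \ref{ulr}(ii) and (iii), both $\E(1-a)$ and $\E'(1-a)$ are $0$-regular. A tensor product of $0$-regular vector bundles on $\PP^n$ is $0$-regular \cite[Prop.~1.8.9]{la}; the proof there uses only linear resolutions and is valid in any characteristic. So $\G(1)$ is $0$-regular, and $\G$ has no higher cohomology. On the other hand, the identity of $\E$ gives an inclusion $\OO_{\PP^n}(\ell) \subset \G$. Therefore
\begin{equation}
\label{low}
\chi(\G)=h^0(\G) \ge h^0(\OO_{\PP^n}(\ell))=\binom{(n-1)a}{n}.
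\end{equation}
Lemma \ref{ulr}(i), applied to $\E$ and $\E'$, and \eqref{rr} give
$$\chi(\G)=r^2a^{2n+2}\Res_{h=0}\frac{e^{(1-2a)h}(1-e^{-h})^{n+1}\,dh}{(1-e^{-ah})^{2n+2}}.$$
Substituting $w=1-e^{-ah}$, so that $e^{-h}=(1-w)^{1/a}$ and $dh=\frac{dw}{a(1-w)}$, we find that $\chi(\G)=r^2\chi_{a,n}$, in the notation \eqref{chi} of the appendix. Now \eqref{low} and Lemma \ref{est} imply that
\[r^2>\frac{1.05^{2n}}{36\sqrt n}. \qedhere\]
\end{proof}

\appendix
\section{Power series associated to Ulrich bundles on Veronese varieties}

Given integers $a \ge 2$ and $n \ge 1$, define the numbers $s_i$ and the series $G$ by
\begin{equation}
\label{gi}
\left(\frac{a\sinh(h/2)}{\sinh(ah/2)}\right)^{n+1}=\sum_{i \ge 0}s_i(-h^2)^i, \qquad G(x)=\sum_{i \ge 1}(2i-1)!\,s_ix^i.
\end{equation}

\begin{lemma}
\label{sign}
If $m \ge 1$ and $0<r<2m$, then $[x^m]\exp(-rG(x))<0$.
\end{lemma}
\begin{proof}
By Euler's product formula,
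$$\frac{a\sinh(h/2)}{\sinh(ah/2)}=\prod_{d \ge 1, \ a \nmid d}\left(1+\frac{a^2h^2}{4\pi^2d^2}\right)^{-1}.$$
Hence $s_i$ is the complete homogeneous symmetric function of degree $i$ in a summable sequence of positive numbers. In particular $s_i>0$. A monomial of degree $i+j$ can be written in at most $\binom{i+j}{i}$ ways as a product of monomials of degrees $i$ and $j$, so
\begin{equation}
\label{super}
(i!\,s_i)(j!\,s_j) \le (i+j)!\,s_{i+j}.
\end{equation}
Let $g_i=(2i-1)!/i!$. We claim that
\begin{equation}
\label{conv}
j\sum_{i=1}^{j-1}g_ig_{j-i} \le g_j \ \hbox{ for all } j \ge 2.
\end{equation}
For $j=2,3,4,5$ this reads $2 \le 3$, $18 \le 20$, $196 \le 210$ and $2700 \le 3024$. Let $j \ge 6$. The ratio $g_{i+1}/g_i=2i(2i+1)/(i+1)$ increases with $i$, so $g_ig_{j-i} \le g_2g_{j-2}$ for $2 \le i \le j-2$. Hence the sum in \eqref{conv} is at most $2g_{j-1}+3(j-3)g_{j-2}$, and
$$\frac{j}{g_j}\sum_{i=1}^{j-1}g_ig_{j-i} \le \frac{j^2}{(j-1)(2j-1)}+\frac{3j^2}{4(2j-1)(2j-3)} \le \frac{36}{55}+\frac{3}{11}<1.$$
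This proves \eqref{conv}.

Since $[x^i]G=g_i \cdot i!\,s_i$, the inequalities \eqref{super} and \eqref{conv} give that $x(G^2)' \le G$ coefficientwise. Therefore, for $l \ge 1$,
$$x(G^{l+1})'=\frac{l+1}2\,G^{l-1}\,x(G^2)' \le \frac{l+1}2\,G^l$$
coefficientwise. Setting $\tau_l=\frac{r^l}{l!}[x^m]G^l \ge 0$, we deduce that $\tau_{l+1} \le \frac{r}{2m}\tau_l$. As $\tau_1>0$ and $r<2m$, we conclude that
\[[x^m]\exp(-rG)=-(\tau_1-\tau_2)-(\tau_3-\tau_4)-\cdots<0. \qedhere\]
\end{proof}

Next, set
\begin{equation}
\label{chi}
\psi(w)=a\big(1-(1-w)^{1/a}\big), \qquad \chi_{a,n}=a^n\,[w^{2n+1}]\,(1-w)^{1-1/a}\psi(w)^{n+1}.
\end{equation}

\begin{lemma}
\label{est}
For all $a \ge 2$ and $n \ge 3$ we have
$$\chi_{a,n}<\frac{36\sqrt n}{1.05^{2n}}\binom{(n-1)a}{n}.$$
\end{lemma}
\begin{proof}
Set $\omega=1.05^2=1.1025$ and $\varepsilon=(\frac{a}{a-1})^{a-1}$, so that $\varepsilon<e$. The series $\psi$ and $1-(1-w)^{1-1/a}$ have nonnegative coefficients. Hence, for every real $w_0 \in (0,1)$,
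\begin{equation}
\label{cauchy}
\chi_{a,n} \le a^n[w^{2n+1}]\psi^{n+1} \le a^n\frac{\psi(w_0)^{n+1}}{w_0^{2n+1}} \le a^n\left(\frac{\psi(w_0)}{w_0^2}\right)^{n+1}.
\end{equation}
We choose $w_0=1-y^a$, where $y=\frac{a-1}{a-1+\theta}$ and $\theta=\frac54$. Then $\psi(w_0)=a(1-y)$ and $w_0=a(1-y)y^{(a-1)/2}\kappa$, where
$$\kappa=\frac1a\sum_{j=0}^{a-1}\cosh\Big(\Big(j-\frac{a-1}2\Big)\log y\Big) \ge 1+\frac{a^2-1}{24}(\log y)^2.$$
The inequality $\log(1+x) \ge \frac{2x}{2+x}$ for $x \ge 0$ gives $|\log y| \ge \theta/(a-\frac38)$. Also $(a-\frac38)^2 \le a^2-1$ for $a \ge 2$. Thus $\kappa \ge 1+\frac{\theta^2}{24}=\frac{409}{384}$ and
$$\frac{\psi(w_0)}{w_0^2}=\frac{1}{\kappa^2a(1-y)y^{a-1}}=\frac{\varepsilon}{\theta\kappa^2}\left(1+\frac{\theta-1}{a}\right)^a \le \frac{\varepsilon\, e^{1/4}}{\theta\kappa^2}<\frac{\varepsilon}{\omega},$$
because $\frac54(\frac{409}{384})^2e^{-1/4}>1.104$. By \eqref{cauchy} we get
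\begin{equation}
\label{up}
\chi_{a,n}<a^n\varepsilon^{n+1}\omega^{-n-1}.
\end{equation}
On the other hand, the standard estimate of binomial coefficients \cite[Ch.~10, Lemma~7]{ms} states that $\binom{ma}{m} \ge (a\varepsilon)^m/\sqrt{8m(1-1/a)}$ for $m \ge 1$. Therefore
$$\binom{(n-1)a}{n}=\frac{(n-1)(a-1)}{n}\binom{(n-1)a}{n-1} \ge \frac{a^n\varepsilon^{n-1}}{n}\sqrt{\frac{(n-1)(1-1/a)}{8}} \ge a^n\varepsilon^{n-1}\frac{\sqrt{n-1}}{4n}.$$
Comparing with \eqref{up}, and using that $n/(n-1) \le 3/2$, we find that
\[\chi_{a,n}\Big/\binom{(n-1)a}{n}<\frac{4e^2}{\omega}\sqrt{\frac32}\cdot\frac{\sqrt n}{\omega^n}<\frac{36\sqrt n}{\omega^n}. \qedhere\]
\end{proof}

\end{document}
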